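\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide,parskip,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\stair}{\operatorname{Stair}}
\newcommand{\thin}{\operatorname{Thin}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\tr}{\operatorname{tr}}

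\title{Markov staircases after stabilisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask which rational homology ellipsoids embed symplectically into $\CP^2$ once domain and target are both multiplied by $\CC^n$. For every Markov number we give the answer for all domains with at least half the volume of $\CP^2$: the four-dimensional staircase survives, and beyond it the problem is governed by a single hyperbola. This extends the theorem of McDuff and Siegel on ordinary ellipsoids, of which we obtain a new proof. The obstruction comes from the Hodge theory of the disc potential of a monotone torus.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{What survives stabilisation?}

Most sharp results on symplectic embeddings in dimension four rest on positivity of intersections. To find out how much of this rigidity depends on the dimension, one \emph{stabilises}: given a four-dimensional domain $U$, one looks for symplectic embeddings
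\[U\times\CC^n\hookrightarrow\CP^2\times\CC^n.\]
Here $n\geq1$, and a line in $\CP^2$ has area $1$. There are three things to ask.
\begin{itemize}
\item[(Q1)] {\bf Persistence.} Which four-dimensional obstructions remain?
\item[(Q2)] {\bf Flexibility.} Which new embeddings appear?
\item[(Q3)] {\bf Size.} How much of the factor $\CC^n$ do the obstructions need?
\end{itemize}

For ordinary ellipsoids, Guth \cite{Guth} discovered that new embeddings do appear, and Hind \cite{Hind} found the best ones by folding. Sharp obstructions were obtained in special cases by Hind and Kerman \cite{HK}, by Cristofaro-Gardiner and Hind \cite{CGH}, who showed that the Fibonacci staircase of \cite{McDSch} persists, and in \cite{CGHM,McD}. McDuff and Siegel \cite{MS24} settled the general case using cuspidal curves and scattering diagrams. For the conjectural picture with other targets, see \cite{MS26}.

Ordinary ellipsoids are the first members of a family indexed by the Markov numbers. The other members, the \emph{pin-ellipsoids} $E_{p,q}(\alpha,\beta)$, are rational homology balls which retract onto Lagrangian pin-wheels. Their four-dimensional embeddings are studied in \cite{ES,ABEHS,ABH,AH}. As far as we know, their stabilised embedding problem has not been solved for any $p\geq2$. Theorem~\ref{thm:main} answers (Q1) and (Q2) for every Markov number, outside two bounded windows of small volume, and Theorem~\ref{thm:obstruction} shows that discs of area $2/3$ suffice in (Q3).

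\subsection{Pin-ellipsoids and their staircases}

\begin{definition}[\cite{ABEHS}]\label{def:E}
Let $1\leq q\leq p$ be coprime and put $e_0=(0,1)$, $e_1=(p^2,pq-1)$. Let $\Delta_{p,q}(\alpha,\beta)$ be the triangle with vertices $0$, $\alpha e_1$ and $\beta e_0$. Make it an almost toric base diagram by adding one node, joined to the origin by a cut in the direction $(p,q)$, and by taking the two edges through the origin as the toric boundary. The associated compact symplectic manifold is the \emph{pin-ellipsoid} $E_{p,q}(\alpha,\beta)$.
\end{definition}

The domain $E_{1,1}(\alpha,\beta)$ is the usual ellipsoid, and $E_{2,1}(\alpha,\alpha)$ is a round codisc bundle of $\RP^2$. The volume of $E_{p,q}(\alpha,\beta)$ is $p^2\alpha\beta$ times that of $\CP^2$. Embeddings of closed sets are always understood to be defined on a neighbourhood.

\begin{definition}
A \emph{Markov triple} is a solution of $p^2+r^2+s^2=3prs$ in positive integers. We set
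\[\stair(p,q)=\bigcup\Big(0,\frac{s}{pr}\Big)\times\Big(0,\frac{r}{ps}\Big),\]
the union being over all Markov triples $(p,r,s)$ with $sq\equiv3r\bmod p$. If there is such a triple, we call $(p,q)$ a \emph{Markov pair}; otherwise $\stair(p,q)$ is empty. We also set
\[\thin(p)=\Big\{(\alpha,\beta)\in\RR_{>0}^2:\frac1\alpha+\frac1\beta>3p^2\Big\},\qquad\sigma_p=\frac12\Big(3+\sqrt{9-4/p^2}\Big).\]
\end{definition}

Evans and Smith \cite{ES} proved that $E_{p,q}(\alpha,\beta)$ can embed into $\CP^2$ only if $(p,q)$ is a Markov pair. Adaloglou, Brendel, Evans, Hauber and Schlenk \cite{ABEHS} proved that, for $\alpha,\beta<\sigma_p$, it embeds exactly when $(\alpha,\beta)\in\stair(p,q)$.

\subsection{The stabilised embedding problem}

\begin{theorem}[Stable Staircase Theorem]\label{thm:main}
Let $(p,q)$ be a Markov pair and $n\geq1$. If
\[(\alpha,\beta)\in\stair(p,q)\cup\thin(p),\]
then $E_{p,q}(\alpha,\beta)\times\CC^n$ embeds symplectically into $\CP^2\times\CC^n$. If $p^2\alpha\beta\geq\frac12$, this condition is also necessary.
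\end{theorem}

\begin{remarks}\label{rmk:main}
\begin{itemize}
\item[(a)] In particular, if $\max\{\alpha,\beta\}\geq\sigma_p$ then an embedding exists if and only if $\frac1\alpha+\frac1\beta>3p^2$. Thus $E_{p,q}(\alpha,\beta)\times\CC^n$ embeds for every $\alpha$ exactly when $\beta\leq1/(3p^2)$.
\item[(b)] For $p=1$ the theorem decides every pair $(\alpha,\beta)$. This recovers the results of \cite{CGH,MS24} for $\CP^2$, without the use of cuspidal curves.
\item[(c)] For $p\geq2$ the theorem is sharp at all but two of the infinitely many inner corners of the staircase. It leaves undecided a bounded window above each of these two corners, in which $p^2\alpha\beta<\frac12$. See Lemma~\ref{lma:windows}, which also justifies (a) and (b).
\end{itemize}
\end{remarks}

\begin{example}
For $(p,q)=(2,1)$ the outer corners of the staircase are $(\frac12,\frac12)$, $(\frac52,\frac1{10})$, $(\frac{29}{10},\frac5{58}),\ldots$ and their mirror images. The stabilised codisc bundle $E_{2,1}(\alpha,\alpha)\times\CC^n$ embeds if and only if $\alpha<\frac12$. For $\alpha\geq\frac32+\sqrt2$, the domain $E_{2,1}(\alpha,\beta)\times\CC^n$ embeds if and only if $\beta<\alpha/(12\alpha-1)$. The undecided windows are $\{\alpha\geq\frac12,\ \beta\geq\frac1{10},\ \alpha\beta<\frac18\}$ and its mirror image.
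\end{example}

\subsection{Obstructions from a finite factor}

The obstruction needs neither all of $\CC^n$ nor any assumption on $(p,q)$. Write $D(R)\subset\CC$ for the closed disc of area $R$.

\begin{theorem}[Obstruction Theorem]\label{thm:obstruction}
Let $1\leq q\leq p$ be coprime, and suppose that $\frac1\alpha+\frac1\beta\leq3p^2$ and $p^2\alpha\beta\geq\frac12$. If $E_{p,q}(\alpha,\beta)\times D(\frac23)^n$ embeds symplectically into $\CP^2\times\CC^n$, then $(p,q)$ is a Markov pair and $(\alpha,\beta)\in\stair(p,q)$.
\end{theorem}

So, for large domains, the Markov equation continues to hold in every dimension.

\begin{remark}
The constant $\frac23$ is optimal for $p=1$. Given $R<\frac23$, choose $\beta>\frac13$ with $\beta+R<1$. Then $D(\beta)\times D(R)$ embeds into $\CP^2$, so $E_{1,1}(\alpha,\beta)\times D(R)$ embeds into $\CP^2\times\CC$ for every $\alpha$.
\end{remark}

\begin{question}
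Can the hypothesis $p^2\alpha\beta\geq\frac12$ be dropped? Can $E_{p,q}(\alpha,\beta)\times\CC$ embed into $\CP^2\times\CC$ for small $\alpha,\beta$ when $(p,q)$ is not a Markov pair?
\end{question}

\subsection{Idea of proof for Theorem \ref{thm:obstruction}}

The known obstructions count holomorphic curves in the complement of a standard embedding. One must then know that the count is the same for every embedding. For ellipsoids this follows by shrinking, and for pin-ellipsoids in dimension four it follows from the isotopy theorem of \cite{ABEHS}. Neither argument is available for stabilised pin-ellipsoids, so we make no comparison with a standard embedding.

Instead we observe that a pin-ellipsoid which is not thin contains a torus that becomes monotone under any embedding. Its disc potential gives a Laurent polynomial $W$ in two variables, about which we know two things. First, the polar of the Newton polygon of $W$ contains a scaled copy of the base diagram. Constraints of this kind appear in the work of Entov--Ganor--Membrez \cite{EGM} and Shelukhin--Tonkonog--Vianna \cite{STV}. Second, by a theorem of Tonkonog \cite{Ton}, the powers of $W$ have the same constant terms as those of $x+y+1/xy$.

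We show that these two facts suffice. The constant terms determine a rank two piece of the homology of the curves $\{W=t\}$. The monodromy of this piece at infinity is integral, and it measures the area of the polar polygon. If the area is large, the piece splits off the Jacobian, which forces the curves to be elliptic and the polygon to be a Markov triangle. The study of Laurent polynomials through such local systems comes from the mirror symmetry programme of \cite{CCGGK}. For a four-dimensional approach to tori in $\CP^2$, see \cite{Tori}.

\subsection{Idea of proof for the embeddings}

The base diagram of a thin pin-ellipsoid lies below the centre of an almost toric base of $\CP^2$. We wind it around the boundary of that base as often as necessary. This gives a symplectic immersion, whose sheets we separate by translations in $\CC$. The translations are compensated by rotations of the torus fibres, which cost no room. This is an almost toric version of the device behind \cite{Guth,Hind}.

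\subsection{Outline of the paper}

Section~\ref{sct:notation} fixes notation and states the results we quote. One of them, Tonkonog's theorem, is stated in \cite{Ton} for closed manifolds, and we explain there why it applies to $\CP^2\times\CC^n$. Section~\ref{sct:tori} constrains the potential. Section~\ref{sct:laurent}, which is purely algebraic, classifies the possible Newton polygons. The main theorems are proved in Section~\ref{sct:proofs}.

\section{Notation and definitions}\label{sct:notation}

\subsection{Base diagrams and heights}

We refer to \cite{Sym,Evans} for almost toric fibrations. We shall use that a base diagram as in Definition~\ref{def:E} determines its total space, and that sliding a node along its eigenline does not change the total space up to symplectomorphism \cite[Chapter 8]{Evans}.

Let $\Sigma_{p,q}$ be the cone spanned by $e_0$ and $e_1$. Its primitive inward normals are
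\[\rho_0=(1,0),\qquad\rho_1=(1-pq,p^2).\]
The \emph{height} of $x\in\Sigma_{p,q}$ is $h(x)=\min\{\rho_0\cdot x,\rho_1\cdot x\}$. The two terms agree on the eigenline $\RR(p,q)$, and the monodromy across the cut takes one to the other. Hence, below the height of the node, $h$ is an affine function for the almost toric affine structure.

Since $e_0+e_1=p\,(p,q)$, the maximum of $h$ on $\Delta_{p,q}(\alpha,\beta)$ is
\begin{equation}\label{eq:c}
c=\frac{p^2\alpha\beta}{\alpha+\beta}.
\end{equation}
It is attained only at the point where the eigenline meets the third side. Note that $(\alpha,\beta)\in\thin(p)$ if and only if $c<\frac13$. We write
\[o=\frac1{3p}(p,q),\]
so that $\rho_0\cdot o=\rho_1\cdot o=\frac13$.

\subsection{Vianna triangles}

For each Markov triple, $\CP^2$ has an almost toric fibration whose base diagram is a moment triangle of $\mathbb P(p_1^2,p_2^2,p_3^2)$, called a \emph{Vianna triangle} \cite{Via}, \cite[Appendix I]{Evans}. Its $i$th corner is equivalent to a cone $\Sigma_{p_i,q_i}$, and the opposite edge has affine length $p_i^2/(p_1p_2p_3)$. It has a \emph{centre} at affine distance $\frac13$ from all three edges. The three cuts run from the vertices towards the centre, and each node may be placed anywhere before the centre. The following description is contained in \cite{ABEHS}.

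\begin{lemma}\label{lma:vianna}
The Vianna triangles having $\Sigma_{p,q}$ as a corner are the triangles $\Delta_{p,q}\big(\frac s{pr},\frac r{ps}\big)$, where $(p,r,s)$ is a Markov triple with $sq\equiv3r\bmod p$.
\end{lemma}

\begin{proof}
Such a triangle belongs to a Markov triple $(p,r,s)$, and we may order $r,s$ so that the edges at the origin have the stated lengths. By the Markov equation, the third edge is
\[\frac s{pr}e_1-\frac r{ps}e_0=\frac p{rs}\Big(s^2,\ 1+\frac{s(sq-3r)}p\Big).\]
Its affine length is $p/(rs)$, and $s$ is coprime to $p$, so $sq\equiv3r\bmod p$. Conversely, this congruence determines $q$, so the triangle of any such triple has the corner $\Sigma_{p,q}$.
\end{proof}

\subsection{Potentials and periods}

Put $X=\CP^2\times\CC^n$. All almost complex structures on $X$ are taken to agree with the product structure outside a compact set. We call a Lagrangian torus $L\subset X$ \emph{monotone} if the area of every class in $H_2(X,L)$ is $\frac16$ of its Maslov index. A class of Maslov index $2$ is determined by its boundary $v\in H_1(L)$. Let $n_v\in\ZZ$ be the signed count of holomorphic discs in this class whose boundary passes through a given point of $L$. It does not depend on the tame almost complex structure. The \emph{potential} of $L$ is the Laurent polynomial $W_L=\sum_vn_vx^v$.

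\begin{theorem}[Tonkonog {\cite[Theorem 1.1]{Ton}}]\label{thm:tonkonog}
Let $L$ be a monotone Lagrangian torus in a closed monotone symplectic manifold $M$. For $k\geq2$, the constant term of $W_L^k$ is $k!$ times the genus zero descendant invariant $\langle\psi^{k-2}\mathrm{pt}\rangle$ of $M$ in Chern number $k$. In particular, it does not depend on $L$.
\end{theorem}

\begin{remark}\label{rmk:convex}
We use the last sentence of this theorem for $M=X$. The proof in \cite{Ton} counts spheres with a local constraint at one point, and evaluates the count by stretching the neck around $L$. Closedness serves to make the moduli spaces compact. In $X$, choose a ball $B\subset\CC^n$ such that $\CP^2\times B$ contains the tori being compared and the supports of all perturbations. Outside $B$, the $\CC^n$-component of every sphere, disc or punctured sphere in the argument is holomorphic. By the maximum principle, none of these curves leaves $\CP^2\times B$, and the proof is unchanged. Equivalently, one may work in the closed manifold $\CP^2\times T^{2n}$ with a large torus factor, in which $L$ is monotone on $\pi_2$.
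\end{remark}

\begin{definition}
A Laurent polynomial $W$ \emph{has the period of the plane} if the constant term of $W^k$ is $(3d)!/(d!)^3$ for $k=3d$, and is zero when $3\nmid k$.
\end{definition}

\begin{corollary}\label{cor:period}
The potential of every monotone torus in $X$ has the period of the plane.
\end{corollary}

\begin{proof}
The product of the Clifford torus with $n$ circles of area $\frac13$ is monotone. Its potential is $x+y+1/xy+z_1+\cdots+z_n$ \cite{Cho}, which has the period of the plane. This deals with $k\geq2$. For $k=1$, note that $X$ has no class of Chern number $1$.
\end{proof}

We also need a fact from linear algebra \cite[Propositions 2.1 and 2.2]{MNW}. If the segment joining two symplectic forms on a vector space consists of nondegenerate forms, then the space of complex structures tamed by both is nonempty and contractible. Consequently, if two symplectic forms on a manifold are joined by such a segment, then an almost complex structure tamed by both on a closed subset extends to one tamed by both everywhere.

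\section{Tori in stabilised pin-ellipsoids}\label{sct:tori}

Throughout this section, suppose that we are given a symplectic embedding
\[\iota\colon E_{p,q}(\alpha,\beta)\times D(R)^n\hookrightarrow X,\qquad\text{where }c>\tfrac13\text{ and }R>\tfrac23.\]
Write $\Delta=\Delta_{p,q}(\alpha,\beta)$, so that $o$ is an interior point of $\Delta$. Place the node between the origin and $o$. Let $y_j=\pi|z_j|^2$ be the action coordinates on $D(R)^n$, and let $L$ be the image under $\iota$ of the torus $\{x=o,\ y_1=\cdots=y_n=\frac13\}$. We identify $H_1(L)$ with $\ZZ^2\oplus\ZZ^n$.

\begin{lemma}[Monotonicity]\label{lma:monotone}
The torus $L$ is monotone in $X$.
\end{lemma}

\begin{proof}
Over segments from $o$ to the two toric edges there are discs with boundaries $\rho_0$ and $\rho_1$. Together with the $n$ coordinate discs, this gives $n+2$ discs of area $\frac13$ and Maslov index $2$, whose boundaries span $H_1(L;\QQ)$. These discs and the line therefore span $H_2(X,L;\QQ)$. The line has area $1$ and Maslov index $6$.
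\end{proof}

\subsection{Moving the torus}

\begin{lemma}\label{lma:flux}
Suppose that a neighbourhood of $L$ is identified with $(O\times T^m,\sum dx_i\wedge d\theta_i)$, where $O\subset\RR^m$ is open and $L=\{a\}\times T^m$. If $O$ contains the segment from $a$ to $a+d$, then every $v$ with $n_v\neq0$ satisfies $\frac13+v\cdot d>0$.
\end{lemma}

\begin{proof}
The segment can be prolonged slightly within $O$. Hence there is a compactly supported function $\varphi\colon O\to\RR$ with $\varphi(a)=1$ whose derivative $\partial_d\varphi$ along $d$ is everywhere greater than $-1$. Extend the $1$-form $\lambda=\varphi\sum d_i\,d\theta_i$ by zero to $X$. On $O\times T^m$ we have
\[(\omega+s\,d\lambda)^m=(1+s\,\partial_d\varphi)\,\omega^m,\]
so $\omega+s\,d\lambda$ is nondegenerate for $s\in[0,1]$. Choose a generic $J$ tamed by both $\omega$ and $\omega+d\lambda$. If $n_v\neq0$, there is a $J$-holomorphic disc $u$ of Maslov index $2$ with boundary $v$. By Stokes' theorem, $0<\int u^*(\omega+d\lambda)=\frac13+v\cdot d$.
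\end{proof}

\begin{corollary}\label{cor:flux}
Let $(v,w)\in\ZZ^2\oplus\ZZ^n$ be an exponent of $W_L$. Then $w_j\geq0$ for all $j$, and
\[\tfrac13+v\cdot(x-o)\geq0\qquad\text{for all }x\in\Delta.\]
\end{corollary}

\begin{proof}
Moving $y_j$ from $\frac13$ to $\frac23$ gives $\frac13+\frac13w_j>0$, and $w_j$ is an integer. If $x$ is an interior point of $\Delta$ off the eigenline, the segment from $o$ to $x$ misses the cut, so Lemma~\ref{lma:flux} applies to it. Such points are dense in $\Delta$.
\end{proof}

\subsection{Two discs which cannot cancel}

\begin{lemma}\label{lma:local}
The exponents $(\rho_0,0)$ and $(\rho_1,0)$ occur in $W_L$ with coefficient $\pm1$.
\end{lemma}

\begin{proof}
Fix one of the two edges, with normal $\rho$. We move $L$ so close to this edge that the discs in question cannot escape from a standard chart.

{\bf Step 1: The chart.} Choose integral affine coordinates $(x_1,x_2)$ centred at an interior point of the edge, with $x_1$ the affine distance to the edge. In these coordinates $o$ is a vector $d=(\frac13,d_2)$. For small $r$, the set
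\[V=\{x_1\leq r,\ |x_2|\leq r,\ y_j\leq\tfrac12\}\]
is a subset of $\CC\times(\RR\times S^1)\times\CC^n$, where $x_1=\pi|\zeta|^2$ on the first factor. Let $J_0$ be standard on $\CC$ and $\CC^n$, and given on $\RR\times S^1$ by the metric $\kappa\,dx_2^2+\kappa^{-1}d\theta_2^2$. Here $\kappa>0$ is fixed with $6\pi\kappa d_2^2\leq1$.

{\bf Step 2: A second symplectic form.} If $r$ is small, there is a function $\chi(x,y)$ with values in $[0,1]$ which equals $1$ on $V$, satisfies $\partial_d\chi>-1$, and is supported near $[0,o]\times\{y_j\leq\frac12\}$. For small $\delta>0$, choose a nondecreasing function $\psi(x_1)$ which vanishes near $0$, equals $1$ for $x_1\geq\delta$, and satisfies $x_1\psi'\leq2$. Put $\varphi=(1-3\delta)\chi\psi$, so that $\partial_d\varphi>-1$.

The map $x\mapsto x+\varphi d$, with all other action-angle coordinates fixed, defines a compactly supported diffeomorphism $F$ of $X$. It carries the torus $L_\delta=\{x=3\delta d,\ y_j=\frac13\}$ to $L$. As in Lemma~\ref{lma:flux}, the segment from $\omega$ to $F^*\omega$ consists of nondegenerate forms.

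We claim that $F^*\omega$ tames $J_0$ on $V$. Where $\psi'=0$ the two forms agree. Elsewhere, $J_0$ is the toric complex structure of the metric $g=dx_1^2/(4\pi x_1)+\kappa\,dx_2^2$ on the base, and taming means that $g(u+d\varphi(u)d,u)>0$ for all $u\neq0$. With $b=(1-3\delta)\psi'$, this quadratic form is
\[\frac{1+b/3}{4\pi x_1}\,u_1^2+\kappa bd_2\,u_1u_2+\kappa\,u_2^2.\]
It is positive definite if $\pi\kappa d_2^2b^2x_1<1+b/3$. This holds because $bx_1\leq2$ and $6\pi\kappa d_2^2\leq1$.

{\bf Step 3: The count.} Extend $J_0$ to an almost complex structure $J$ tamed by both $\omega$ and $F^*\omega$. Then $F_*J$ is tamed by $\omega$, so the coefficient we want is the count of $J$-holomorphic discs on $L_\delta$ with Maslov index $2$ and boundary $(\rho,0)$. These have $\omega$-area $\delta$.

Neither $V$ nor $J_0$ depends on $\delta$, and $L_\delta$ stays a definite distance from $\partial V$. By the monotonicity formula, for small $\delta$ all these discs lie in $V$. There the $\zeta$-component of such a disc is a Blaschke product of degree one, and the other components have winding number zero and are constant. So exactly one disc passes through each point of $L_\delta$, and it is regular.
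\end{proof}

\section{Laurent polynomials with the period of the plane}\label{sct:laurent}

\subsection{Goal and strategy}

Let $W\in\CC[x^{\pm1},y^{\pm1}]$ have Newton polygon $P$. We write
\[P^\vee=\{\xi\in\RR^2:v\cdot\xi\geq-1\text{ for all }v\in P\},\qquad\ell=2\Area(P^\vee).\]

\begin{theorem}[Half-Area Theorem]\label{thm:laurent}
Suppose that $W$ has the period of the plane and that some vertex of $P$ is a primitive lattice vector. Then $9/\ell$ is a positive integer. If $\ell>\frac92$, then $\frac13P^\vee$ is a Vianna triangle.
\end{theorem}

\begin{remark}
The polynomial $x^2+y+1/x^2y$ satisfies the hypotheses and has $\ell=\frac92$. So the bound is sharp, and this is where the hypothesis $p^2\alpha\beta\geq\frac12$ comes from.
\end{remark}

We assume the hypotheses of Theorem~\ref{thm:laurent} for the rest of this section. Let $c_k$ be the constant term of $W^k$. Then
\begin{equation}\label{eq:period}
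\varpi(t):=\sum_{k\geq0}c_kt^{-k-1}=t^{-1}\,{}_2F_1\big(\tfrac13,\tfrac23;1;27/t^3\big).
\end{equation}
This function has a logarithmic singularity at $t=3$. We first compute the monodromy of the curves $\{W=t\}$ at infinity in terms of $P$, and then compare it with the monodromy of $\varpi$.

\subsection{The fibre at infinity}

\begin{lemma}\label{lma:interior}
The origin is an interior point of $P$, and the general fibre of $W$ is irreducible.
\end{lemma}

\begin{proof}
If the origin is not interior, then $P$ lies in a rational half-plane through the origin, and only monomials on the boundary line contribute to the $c_k$. So $\varpi$ is the period of a Laurent polynomial in one variable. By the residue theorem it is algebraic, which contradicts \eqref{eq:period}.

If the general fibre is reducible, Stein factorisation and L\"uroth's theorem give $W=f\circ W_1$ with $f$ a rational function of degree at least $2$. We may assume that $\infty$ is a pole of $f$, and then $W_1$ is a Laurent polynomial. If $f$ has another pole $a$, then $W_1-a$ is a monomial and $P$ is a segment. Otherwise $f$ is a polynomial, and every vertex of $P$ is divisible by $\deg f$. Both are impossible.
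\end{proof}

Choose a smooth complete fan, with consecutive primitive rays $\nu_i$, which refines the normal fan of $P$. On the associated toric surface, $W$ has a pole of order
\[m_i=-\min_{v\in P}v\cdot\nu_i>0\]
along the $i$th boundary divisor $D_i$. Near $D_i\cap D_{i+1}$ it is a monomial times a unit. The points $\nu_i/m_i$ lie on $\partial P^\vee$ and include its vertices, so
\begin{equation}\label{eq:ell}
\ell=\sum_i\frac1{m_im_{i+1}}.
\end{equation}
Also, $\gcd(m_i,m_{i+1})$ is the divisibility of the vertex of $P$ on which $\nu_i$ and $\nu_{i+1}$ are both minimal.

The indeterminacy points of $W$ are smooth points of the toric boundary. Resolve them by repeated blow-ups to obtain a morphism $W\colon Y\to\CP^1$. Its general fibre $C_t$ is a smooth connected projective curve. The fibre at infinity has normal crossings, and its dual graph consists of the cycle $\bigcup D_i$ with trees attached. The form $\Omega=\frac{dx}x\wedge\frac{dy}y$ has poles on $Y$ only along the $D_i$, so $\Omega/dW$ is a holomorphic $1$-form on $C_t$.

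We recall the description of $C_t$ for large $t$ \cite{AC,MM}. Over each component of multiplicity $m$, with its nodes removed, lies an $m$-fold cyclic cover. Over a node $e$ joining multiplicities $m$ and $m'$ lie $g=\gcd(m,m')$ annuli, which the monodromy $T$ around infinity permutes cyclically. For $M$ divisible by all the multiplicities, $T^M$ is the product of Dehn twists in these annuli, with $Mg/(mm')$ twists in each annulus over $e$.

Let $\gamma_e\in H_1(C_t;\ZZ)$ be the sum of the core circles over $e$, oriented so that $T$ permutes them. The boundary of each cyclic cover is null-homologous. Hence $\gamma_e=0$ for the nodes off the cycle, while on the cycle all the $\gamma_e$ agree up to sign with one class $\gamma$.

\begin{lemma}\label{lma:gamma}
We have $\int_\gamma\Omega/dW=\pm2\pi i\,\varpi(t)$, and $\gamma$ is primitive.
\end{lemma}

\begin{proof}
For large $t$, the function $(2\pi i)^2\varpi(t)$ is the integral of $\Omega/(t-W)$ over the unit torus. We may replace this torus by a fixed small torus around a node of the cycle, on which $|W|<|t|$. Now shrink the small torus into the node. The integrand tends to zero, and on the way the torus crosses $C_t$ along $\gamma$. The formula follows by taking residues. In particular $\gamma\neq0$. At a node belonging to the primitive vertex of $P$, the class $\gamma$ is represented by a single simple closed curve, so it is primitive.
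\end{proof}

\begin{lemma}\label{lma:monodromy}
Let $H_u\subset H_1(C_t;\CC)$ be the generalised $1$-eigenspace of $T$. Up to an overall sign,
\[T\delta-\delta=\ell\,\langle\delta,\gamma\rangle\,\gamma\qquad\text{for all }\delta\in H_u.\]
In particular, $T-1$ has rank one on $H_u$.
\end{lemma}

\begin{proof}
Since $(T^M-1)^2=0$, we have $T-1=(T^M-1)/M$ on $H_u$. So $T\delta-\delta$ is a combination of core circles, and it pairs trivially with every core circle. It follows that $\delta$ has the same intersection number $\langle\delta,\gamma_e\rangle/g$ with each of the $g$ circles over $e$. The Picard--Lefschetz formula now gives
\[T\delta-\delta=\pm\sum_e\frac1{mm'}\langle\delta,\gamma_e\rangle\gamma_e.\]
Only the nodes of the cycle contribute, and \eqref{eq:ell} gives the formula. Finally, $\gamma$ is a nonzero element of $H_u$, and the intersection form is nondegenerate on $H_u$.
\end{proof}

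\subsection{A summand of rank two}

Let $\VV\subset H_1(C_t;\QQ)$ be spanned by the orbit of $\gamma$ under the full monodromy group of $W$, and put $\VV_\ZZ=\VV\cap H_1(C_t;\ZZ)$.

\begin{lemma}\label{lma:ranktwo}
The space $\VV$ is a Hodge substructure of rank two. Integration of $\Omega/dW$ identifies $\VV\otimes\CC$, as a monodromy representation, with the span of the branches of $\varpi$.
\end{lemma}

\begin{proof}
By Deligne's theorem \cite[\S4.2]{Del71}, $H_1(C_t;\CC)$ is a direct sum of irreducible representations. By Lemma~\ref{lma:monodromy}, exactly one summand meets $H_u$ in a space on which $T\neq1$. This summand contains the image $\CC\gamma$ of $T-1$, so it equals $\VV\otimes\CC$. No other summand is isomorphic to it. It is therefore an isotypic component, and so a Hodge substructure \cite[Proposition 1.13]{Del87}.

By Lemma~\ref{lma:gamma}, integration maps $\VV\otimes\CC$ onto the span of the branches of $\varpi$, and by irreducibility this map is injective. The span has dimension at most two by \eqref{eq:period}, and at least two because of the logarithmic singularity.
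\end{proof}

\begin{proposition}\label{prp:nine}
Let $\gamma,\delta$ be a basis of $\VV_\ZZ$ and put $k=|\langle\delta,\gamma\rangle|$. Then $k\ell$ is a positive integer dividing $9$.
\end{proposition}

\begin{proof}
Let $A$ and $B$ be the standard monodromies of the hypergeometric equation for ${}_2F_1(\frac13,\frac23;1;s)$ around $s=0$ and $s=1$. The local exponents are $(0,0)$ at both points and $(\frac13,\frac23)$ at infinity. So $A$ and $B$ are unipotent and $\tr(AB)=-1$. Since $A^3-1=3(A-1)$, we get
\[\tr(A^3B)-\tr B=3(\tr(AB)-\tr B)=-9.\]
Under $s=27/t^3$, a loop around $t=\infty$ acts as $A^3$ and a loop around $t=3$ acts as $B$. By Lemma~\ref{lma:ranktwo}, both preserve $\VV_\ZZ$. In particular $T$ is unipotent on $\VV$, so Lemma~\ref{lma:monodromy} shows that, in the basis $\gamma,\delta$,
\[A^3=\begin{pmatrix}1&\pm k\ell\\0&1\end{pmatrix}.\]
Thus $k\ell$ is an integer. If $b\in\ZZ$ is the lower left entry of $B$, then $\tr(A^3B)-\tr B=\pm k\ell b$. So $k\ell b=\pm9$.
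\end{proof}

\subsection{Proof of the Half-Area Theorem (Theorem \ref{thm:laurent})}

By Proposition~\ref{prp:nine}, $9/\ell$ is a positive multiple of $k$. Suppose that $\ell>\frac92$. Then $\ell=9$ and $k=1$.

{\bf Step 1: The curves are elliptic.} As $k=1$, the intersection form on $\VV_\ZZ$ is unimodular. So $H_1(C_t;\ZZ)=\VV_\ZZ\oplus\VV_\ZZ^\perp$, and the Jacobian of $C_t$ splits accordingly as a product of principally polarised abelian varieties. The theta divisor of a smooth connected curve is irreducible, so $\VV_\ZZ^\perp=0$. Hence $C_t$ has genus one.

{\bf Step 2: All vertices of $P$ are primitive.} The $g$ circles over a node of the cycle are disjoint curves on a torus. They are permuted by $T$, which acts unipotently on homology, so they are all homologous. Their sum $\pm\gamma$ is primitive, and therefore $g=1$.

{\bf Step 3: The height of each edge divides its length.} Take an edge of $P$ of lattice length $l$ at lattice distance $m$ from the origin. In suitable coordinates, the terms of $W$ on this edge are $y^{-m}x^af(x)$, where $f$ has degree $l$ and $f(0)\neq0$. By Step 2, both $a$ and $a+l$ are coprime to $m$.

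The part of $C_t$ over the corresponding divisor $D_i$, with discs around $0$, $\infty$ and the roots of $f$ removed, is the cyclic cover $y^m=x^af(x)$. This cover is totally ramified over $0$ and $\infty$. It lies in the complement of a simple closed curve representing $\gamma$, which is an annulus, so it has genus zero. By the Riemann--Hurwitz formula there is no third branch point. Hence $m$ divides the multiplicity of every root of $f$, and so $m$ divides $l$.

{\bf Step 4: Conclusion.} Let $S$ be the toric surface whose fan consists of the cones over the edges of $P$. By Step 2, $P^\vee$ is its anticanonical polygon, so $K_S^2=\ell=9$. By Step 3, each cone is of the type $\frac1{dm^2}(1,dmj-1)$ with $d=l/m$ and $\gcd(j,m)=1$. That is, $S$ has only T-singularities. Noether's formula
\[K_S^2+\operatorname{rank}\operatorname{Pic}(S)+\sum(d-1)=10\]
from \cite[Proposition 2.6]{HP} shows that $S$ has Picard rank one. By \cite[Theorem 4.1]{HP}, a toric surface of Picard rank one with T-singularities and $K^2=9$ is $\mathbb P(p_1^2,p_2^2,p_3^2)$ for a Markov triple. Its anticanonical polygon is three times the Vianna triangle. \qed

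\section{Pin-ellipsoids in the stabilised plane}\label{sct:proofs}

\subsection{Proof of the Obstruction Theorem (Theorem \ref{thm:obstruction})}

The given embedding extends to $E_{p,q}(\alpha',\beta')\times D(R)^n$ for some $\alpha'>\alpha$, $\beta'>\beta$ and $R>\frac23$. The triangle $\Delta=\Delta_{p,q}(\alpha',\beta')$ has maximal height greater than $\frac13$ and area greater than $\frac14$. Let $L$ be the monotone torus of Section~\ref{sct:tori}.

By Corollary~\ref{cor:flux}, $W_L$ has no negative powers of the last $n$ variables. Let $W$ be obtained by setting these variables to zero. Then $W^k$ and $W_L^k$ have the same constant term, so $W$ has the period of the plane by Corollary~\ref{cor:period}. Let $P$ be its Newton polygon. We have
\begin{equation}\label{eq:sandwich}
\Delta\subset o+\tfrac13P^\vee\subset\Sigma_{p,q}.
\end{equation}
The first inclusion is Corollary~\ref{cor:flux}. The second holds because $\rho_0,\rho_1\in P$ by Lemma~\ref{lma:local}, and $\frac13+\rho_i\cdot(x-o)=\rho_i\cdot x$.

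For every $x$ on the edge of $\Delta$ with normal $\rho_0$, the function $v\mapsto v\cdot(x-o)$ attains its minimum over $P$ at $\rho_0$. These vectors $x-o$ span a two-dimensional cone, so the primitive vector $\rho_0$ is a vertex of $P$. Moreover,
\[2\Area(P^\vee)\geq18\Area(\Delta)>\tfrac92.\]
By Theorem~\ref{thm:laurent}, $o+\frac13P^\vee$ is a Vianna triangle, and by \eqref{eq:sandwich} it has $\Sigma_{p,q}$ as a corner. Lemma~\ref{lma:vianna} gives a Markov triple $(p,r,s)$ with $sq\equiv3r\bmod p$ such that
\[\alpha<\alpha'\leq\frac s{pr},\qquad\beta<\beta'\leq\frac r{ps}.\]
Thus $(\alpha,\beta)\in\stair(p,q)$. \qed

\subsection{Winding thin pin-ellipsoids}

\begin{proposition}\label{prp:winding}
If $(p,q)$ is a Markov pair and $(\alpha,\beta)\in\thin(p)$, then $E_{p,q}(\alpha,\beta)\times\CC$ embeds symplectically into $\CP^2\times\CC$.
\end{proposition}

\begin{proof}
As $\thin(p)$ is open, it suffices to embed the interior. Write $\Delta=\Delta_{p,q}(\alpha,\beta)$, and recall that its maximal height $c$ is less than $\frac13$.

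{\bf Step 1: An immersion of bases.} Choose a Vianna triangle $\mathfrak D$ with corner $\Sigma_{p,q}$. Let $h_{\mathfrak D}$ be the least of the affine distances to its three edges. This agrees with $h$ near the open segment from $0$ to $o$. Choose $c''<c'<c$ so close to $c$ that the cap $\Delta^+=\Delta\cap\{h\geq c''\}$ lies in the part of $\mathfrak D$ where $h_{\mathfrak D}=h$ and misses the other two cuts. In both $\Delta$ and $\mathfrak D$, put the node on the line $\RR(p,q)$ at height $c'$. Put the other two nodes of $\mathfrak D$ at heights between $c$ and $\frac13$.

The region $\{h_{\mathfrak D}<c'\}$ contains no nodes. It is an integral affine annulus, foliated by the closed straight level curves of $h_{\mathfrak D}$. Its universal cover is a strip $\RR\times[0,c')$ with affine coordinates $(\tau,h)$, and the deck group translates each level line freely. The region $\{h<c'\}\subset\Sigma_{p,q}$ is also such a strip. So the identity map near the common cut extends to a covering
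\[\{h<c'\}\to\{h_{\mathfrak D}<c'\}.\]
On the connected set $\Delta\cap\{c''\leq h<c'\}$ this covering agrees with the inclusion $\Delta^+\subset\mathfrak D$. The two maps therefore combine to give an immersion of almost toric bases $j\colon\Delta\to\mathfrak D$, which preserves heights.

Pull back the almost toric fibration of $\CP^2$ along $j$. The result is an almost toric manifold $\mu\colon E\to\Delta$, together with a symplectic immersion $\hat\jmath\colon E\to\CP^2$ which is injective on each fibre. Its base diagram is that of $E_{p,q}(\alpha,\beta)$, so we may identify the interiors of the two manifolds.

{\bf Step 2: A function which separates the sheets.} Suppose that $b\neq b'$ and $j(b)=j(b')$. These points have the same height, and $j$ is injective on $\Delta^+$. So they lie below height $c''$ and differ by a deck transformation. In particular $\tau(b)\neq\tau(b')$. The set of such pairs is compact, since $\Delta$ is compact and $j$ is locally injective.

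Let $\eta(h)$ be a smooth function equal to $1$ for $h\leq c''$ and to $0$ for $h\geq\frac12(c''+c')$. For large $K$, the function $f=K\eta(h)\tau$ satisfies
\[|f(b)-f(b')|\geq1\]
for all such pairs. It vanishes near the node, and $f\circ\mu$ is smooth. The Hamiltonian flow $\phi^u$ of $f\circ\mu$ preserves each fibre of $\mu$, so it is defined for all times $u$.

{\bf Step 3: The embedding.} The plane $\CC$ is symplectomorphic to the strip $\RR\times(0,1)$, with coordinates $(u,v)$. The time-one map of the Hamiltonian $u\cdot(f\circ\mu)$ on $E\times\RR^2$ is
\[(m,u,v)\mapsto\big(\phi^u(m),\,u,\,v\pm f(\mu(m))\big),\]
where the sign depends only on conventions. Restrict it to $E\times\RR\times(0,1)$ and compose with $\hat\jmath\times\mathrm{id}$. This is a symplectic immersion into $\CP^2\times\RR^2$.

Suppose that two points, lying over $b$ and $b'$, have the same image. Then $j(b)=j(b')$. Comparing last coordinates gives $|f(b)-f(b')|<1$, so $b=b'$. Since $\hat\jmath$ is injective on the fibre over $b$, the two points coincide.
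\end{proof}

\subsection{Proof of the Stable Staircase Theorem (Theorem \ref{thm:main})}

If $(\alpha,\beta)\in\stair(p,q)$, then by Lemma~\ref{lma:vianna} the base diagram of $E_{p,q}(\alpha,\beta)$ fits into the corner of a Vianna triangle. After sliding the other two nodes out of the way, this gives an embedding into $\CP^2$, as in \cite{ABEHS}. If $(\alpha,\beta)\in\thin(p)$, we use Proposition~\ref{prp:winding}. In both cases we multiply by the identity on the remaining factors. Necessity for $p^2\alpha\beta\geq\frac12$ is Theorem~\ref{thm:obstruction}. \qed

It remains to locate the pairs which the theorem does not decide. The triples defining $\stair(p,q)$ are $(p,m_i,m_{i+1})$, $i\in\ZZ$, for a sequence with
\[m_{i-1}+m_{i+1}=3pm_i,\qquad m_{i-1}m_{i+1}=m_i^2+p^2,\]
see \cite[\S1.5]{ABEHS}. Exactly two terms of this sequence are smaller than $p$ if $p\geq2$, and none is if $p=1$. The inner corners of the staircase are the points $\big(\frac{m_i}{pm_{i-1}},\frac{m_i}{pm_{i+1}}\big)$, which lie on the boundary of $\thin(p)$.

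\begin{lemma}\label{lma:windows}
Let $(p,q)$ be a Markov pair. Suppose that $(\alpha,\beta)\notin\stair(p,q)\cup\thin(p)$ and $p^2\alpha\beta<\frac12$. Then $\alpha+\beta<\frac32$, and there is an index $i$ with $m_i<p$ such that $\alpha\geq\frac{m_i}{pm_{i-1}}$ and $\beta\geq\frac{m_i}{pm_{i+1}}$.
\end{lemma}

\begin{proof}
By \eqref{eq:c}, $p^2\alpha\beta=c(\alpha+\beta)\geq\frac13(\alpha+\beta)$. So $\alpha+\beta<\frac32<\sigma_p$. Hence
\[1/\alpha<3p^2-1/\sigma_p=p^2\sigma_p.\]
The widths $\frac{m_{i+1}}{pm_i}$ of the rectangles increase from $1/(p^2\sigma_p)$ to $\sigma_p$. Therefore $\frac{m_i}{pm_{i-1}}\leq\alpha<\frac{m_{i+1}}{pm_i}$ for some $i$. Since $(\alpha,\beta)$ is outside the staircase, $\beta\geq\frac{m_i}{pm_{i+1}}$. It follows that
\[\frac12>p^2\alpha\beta\geq\frac{m_i^2}{m_i^2+p^2},\]
and so $m_i<p$.
\end{proof}

\end{document}
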